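# Continuous isospectral deformations of planar domains with Neumann boundary condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a continuous one-parameter family of pairwise non-congruent Jordan domains in the plane with the same discrete Neumann spectrum. Their boundaries are rectifiable and $C^\infty$ except at one point. More generally, every continuous path of smooth planar domains becomes Neumann isospectral after a modification inside an arbitrarily small disc about one boundary point. The proof uses the frequency-dependent response of micro-resonators studied by Kohn and Shipman.

## 1. Introduction

An *isospectral deformation* of a plane domain is a one-parameter family of domains whose Dirichlet, or Neumann, spectrum is constant, including multiplicities [HZ; Z, §5]. It is *trivial* if the domains are congruent. Whether any bounded connected plane domain has a nontrivial isospectral deformation is the deformation version of Kac's question [K], "Can one hear the shape of a drum?" We show that for the Neumann condition such deformations exist.

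### Previous results

Gordon, Webb and Wolpert [GWW] found a pair of non-congruent polygons that are both Dirichlet and Neumann isospectral. Buser, Conway, Doyle and Semmler [BCDS] found further pairs; see the survey [GT]. Strictly convex pairs were recently found for the Steklov problem [HST]. Continuous isospectral families exist among closed Riemannian manifolds [GW]. To my knowledge, no infinite isospectral family of non-congruent bounded connected plane domains was known, for either boundary condition and in any regularity class.

The results for smooth domains point towards rigidity. Dirichlet isospectral sets are compact [OPS], and Sarnak conjectured that they consist of isolated domains (see [DKW]). Rigidity theorems under symmetry assumptions, covering the Neumann condition, are proved in [HZ] and [DKW].

In the other direction, Colin de Verdière [CdV] prescribed any finite number of simple Neumann eigenvalues. Hempel, Seco and Simon [HSS] prescribed the essential Neumann spectrum. Hempel, Kriecherbauer and Plankensteiner [HKP] prescribed in addition a bounded part of the discrete spectrum; see the survey [BK]. None of these results controls all the eigenvalues of an operator with compact resolvent.

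### New results

For a bounded connected open set $\Omega\subset\mathbb R^2$, let $0=\mu_0(\Omega)\le\mu_1(\Omega)\le\cdots$ be the min–max values of $\int|\nabla u|^2/\int u^2$ on $H^1(\Omega)$. If they tend to infinity, the Neumann Laplacian has compact resolvent and they are its eigenvalues, with multiplicity.

A *smooth domain* is a bounded connected open set with $C^\infty$ boundary. Throughout, $T$ is a finite disjoint union of nondegenerate compact intervals. A family $(\Omega_t)_{t\in T}$ of smooth domains is *continuous* if, on each interval, $\overline{\Omega_t}$ is the image of the closure of a fixed smooth domain under an embedding that depends continuously on $t$ in the $C^\infty$ topology. Let $B_\delta$ be the open disc of radius $\delta$ about $0$.

**Theorem.** *Let $(\Omega_t)_{t\in T}$ be a continuous family of smooth planar domains with $0\in\partial\Omega_t$, and let $\varepsilon>0$. There are homeomorphisms $H_t$ of $\mathbb R^2$ and numbers $0=\nu_0<\nu_1<\nu_2<\cdots\to\infty$ such that:*

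1. *$\mu_j(H_t(\Omega_t))=\nu_j$ for all $j\ge0$ and all $t\in T$.*
2. *$H_t$ fixes $0$, is the identity outside $B_\varepsilon$, and is a $C^\infty$ diffeomorphism of $\mathbb R^2\setminus\{0\}$.*
3. *$H_t$ and $H_t^{-1}$ depend continuously on $t$, uniformly on $\mathbb R^2$ and in $C^\infty_{\rm loc}(\mathbb R^2\setminus\{0\})$.*
4. *$\operatorname{length}\partial H_t(\Omega_t)\le\operatorname{length}\partial\Omega_t+\varepsilon$.*

**Corollary.**

*(a) There is a continuous family of pairwise non-congruent rectifiable Jordan domains, each smooth except at one boundary point, with the same discrete Neumann spectrum and non-constant area.*

*(b) For every $k$ there are plane domains with $0,1,\dots,k$ holes and the same discrete Neumann spectrum.*

*(c) Nontrivial continuous Neumann isospectral deformations of bounded domains exist in $\mathbb R^d$ for every $d\ge2$.*

*Proof.* For (a), take the discs of radius $t\in[1,2]$ centred at $(0,-t)$, and take $\varepsilon$ small. All but length $O(\varepsilon)$ of the new boundary lies on a circle of radius $t$, so the congruence class determines $t$. The area is $\pi t^2+O(\varepsilon^2)$. For (b), use constant families on $k+1$ intervals. For (c), take the product of (a) with a cube. ∎

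The Theorem is false without the singular point, because Weyl's law forces isospectral smooth domains to have equal areas. Its Dirichlet analogue fails for the same reason. We make no claim about Sarnak's conjecture or about the existence of Dirichlet deformations. Inside $B_\varepsilon$ we prove continuity in $t$, not differentiability.

### The idea

Kohn and Shipman [KS] study small resonators whose coupling to the surrounding medium is scaled so that their resonance survives as they shrink. The field inside a resonator becomes a constant, equal to a frequency-dependent multiple of the field outside. For a lossless resonator with resonant eigenvalue $r$, their relation $h_{\rm i}=m\,h_{\rm e}$ reads
$$u_{\rm inside}=\frac{r}{r-\lambda}\,u_{\rm outside}.\tag{1}$$
They use it to compute an effective permeability. We use it in two other ways.

* **Away from resonance**, the factors $(r-\lambda)^{-1}$ for distinct $\lambda$ are independent functions of $r$. This gives independent control of any finite set of simple eigenvalues, over a small range (§4).
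* **At resonance**, a resonator can exchange its eigenvalue with one of the domain while the total spectrum stays fixed. By repeated exchanges, an eigenvalue of the domain can travel a long distance along a fixed grid of resonator eigenvalues (§5).

We make more and more eigenvalues constant in this way, and pass to the limit in §6.

The resonators are classical "rooms and passages", and spectral limits like Lemma 2(a) are well known [AHH, HSS]. Preserving finitely many eigenvalues by transversality follows [CdV]. Lemma 5 is a constrained form of the von Neumann–Wigner codimension-two principle; compare [T].

## 2. Two standard tools

All functions are real. Let $u,v$ be Neumann eigenfunctions of a smooth domain $\Omega$ with the same eigenvalue $\lambda$. For a smooth vector field $X$ put
$$h(u,v)[X]=\int_\Omega(\nabla u\cdot\nabla v-\lambda uv)\operatorname{div}X-\nabla u\cdot(DX+DX^{\mathsf T})\nabla v .\tag{2}$$

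We use the following standard perturbation theory, obtained by pulling the forms back to a fixed domain [Ka, Ch. VII]. Let $\Omega$ be moved by diffeomorphisms depending smoothly on a parameter $c$ and continuously on other parameters. Let $u_1,\dots,u_m$ be an orthonormal basis of the eigenspace of $\lambda$. Then the $m$ nearby eigenvalues are those of a symmetric matrix $E$, which is smooth in $c$ and jointly continuous together with its $c$-derivatives. At the initial domain, the derivative of $E_{ab}$ along a motion with velocity $X$ is $h(u_a,u_b)[X]$.

In particular, the sum of a group of eigenvalues separated from the rest of the spectrum is smooth in $c$, with derivative $\sum_a h(u_a,u_a)[X]$.

**Lemma 1 (correction).** *Let $Y$ be a compact metric space. Let $f(z,p)\in\mathbb R^m$ and $D_pf(z,p)$ be continuous for $z\in Y$ and $p$ near $0\in\mathbb R^k$. Suppose that every $D_pf(z,0)$ is onto. Then there is a continuous function $p(z,\beta)=O(|\beta|)$, defined for $z\in Y$ and small $\beta\in\mathbb R^m$, with $f(z,p(z,\beta))=f(z,0)+\beta$.*

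*Proof.* Put $A_z=D_pf(z,0)$ and $R_z=A_z^{\mathsf T}(A_zA_z^{\mathsf T})^{-1}$. For small $\beta$, the map $q\mapsto q-f(z,R_zq)+f(z,0)+\beta$ is a $\frac12$-contraction of a small ball, uniformly in $z$. Take $p=R_zq$ at its fixed point. ∎

## 3. Resonators

Use coordinates $(\xi,\eta)$. Fix a smooth convex domain $C_0\subset(-1,1)\times(0,2)$ of area $1$ whose boundary contains a segment of $\{\eta=0\}$ centred at $0$. Round the two corners of $\{\eta<0\}\cup\{|\xi|<\frac12\}$ smoothly, by adding material within distance $\frac14$ of them. Let $W_0$ be the part of the result with $0\le\eta\le1$.

Suppose a domain coincides with $\{\eta<0\}$ near the point $(x,0)$, which we also denote by $x$. For $r>0$ and small $\sigma>0$ put
$$w=\sigma^3,\qquad \ell=\sigma/r,\qquad\text{so that}\quad w/\ell=r\sigma^2 .$$
The *resonator* with position $x$, *pitch* $r$ and *size* $\sigma$ consists of three pieces:

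* the collar $W=(x,0)+wW_0$;
* the neck $S=(x-\frac w2,x+\frac w2)\times[w,w+\ell]$;
* the chamber $C$, made of an upside-down copy of $W$ on top of $S$ and the cavity $(x,2w+\ell)+\sigma C_0$.

Attaching it gives a smooth domain that depends smoothly on $(x,r,\sigma)$. We have $|C|=\sigma^2+O(\sigma^6)$. The resonator lies in the *box* $[x-\sigma,x+\sigma]\times[0,(4+1/r)\sigma]$, and it adds length $O(\sigma+\sigma/r)$ to the boundary.

Write $u^-$ and $u^+$ for the means of a function $u$ over the bottom and top ends of $S$.

**Lemma 2.** *Let smooth domains $D_i$ converge smoothly to $D$, all coinciding with $\{\eta<0\}$ in fixed discs about distinct points $x_1,\dots,x_q$. Form $\Omega_i$ by attaching to $D_i$ resonators whose parameters tend to $(x_k,r_k,0)$, where $r_k>0$ and $1\le k\le q$. Let $A$ be the direct sum of the Neumann Laplacian of $D$ and $\operatorname{diag}(r_1,\dots,r_q)$.*

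*(a) For every $j$, $\mu_j(\Omega_i)$ tends to the corresponding eigenvalue of $A$.*

*(b) A sequence $u$ of normalized eigenfunctions of $\Omega_i$ with bounded eigenvalues $\lambda$ has a subsequence converging to a normalized eigenvector $(\varphi,\zeta)$ of $A$. This means that $u\to\varphi$ in $H^1(D)$ and that $\sigma u^+\to\zeta_k$ at the $k$-th resonator. Orthogonality is preserved in the limit.*

*(c) Along this subsequence, at the $k$-th resonator,*
$$u^-\to\varphi(x_k),\qquad (r-\lambda)u^+=r\,u^-+o(1).\tag{3}$$

*(d) Let $u,v$ be two such sequences with the same eigenvalues, and let $X_r$ be the velocity field of a change of one pitch. Then*
$$h(u,v)[X_r]=\sigma^2(u^+-u^-)(v^+-v^-)+O\big(\sigma^4(1+|u^+|)(1+|v^+|)\big).\tag{4}$$

Here the index $i$ is suppressed in $u,v,\lambda,r,\sigma$. We identify $D_i$ with $D$ by diffeomorphisms that tend to the identity and, near each $x_k$, are translations matching the attachment points. The second relation in (3) is (1).

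*Proof.* **Basic estimates.** Consider one resonator and put $L=|\log\sigma|$. Let $P_a$ be the lower half-disc of radius $a$ about $x$.

The set $P_{2w}\cup W$ is a scaled copy of a fixed Lipschitz domain. By the Poincaré and trace inequalities, $u^-$ differs by $O(\|\nabla u\|_{L^2(P_{2w}\cup W)})$ from the mean of $u$ over $P_{2w}$, and also from its mean over the bounding semicircle. The means over $P_a$ and $P_{2a}$ differ by $O(\|\nabla u\|_{L^2(P_{2a})})$. We double the radius $O(L)$ times, once in $D$ and once in the chamber. For $u$ bounded in $H^1(\Omega_i)$ this gives
$$|u^-|\lesssim L,\qquad \|u-u^+\|_{L^2(C)}\lesssim\sigma L\,\|\nabla u\|_{L^2(C)} .\tag{5}$$

On $S$ write $u=\bar u(\eta)+u^\perp$, where $\bar u$ is the cross-sectional mean. Then $\|u^\perp\|_{L^2(S)}\lesssim w$ and $\|\bar u-u^-\|_{L^2(S)}\lesssim\ell$. Together with (5), the Poincaré inequality on $P_{2w}\cup W$, and Cauchy–Schwarz along the neck, we get
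$$\|u\|_{L^2(W\cup S)}\lesssim\sigma,\qquad \int_S|\nabla u|^2\ge r\sigma^2(u^+-u^-)^2 .\tag{6}$$

Let $\theta$ equal $1$ on $C$, $(\eta-w)/\ell$ on $S$, and $0$ elsewhere. Then
$$\int\nabla u\cdot\nabla\theta=r\sigma^2(u^+-u^-).\tag{7}$$

**(a) and (b).** By (5) and (6), every sequence bounded in $H^1(\Omega_i)$ has a subsequence with $u\rightharpoonup\varphi$ in $H^1(D)$ and $\sigma u^+\to\zeta_k$. Its $L^2$ inner products converge to those of $L^2(D)\oplus\mathbb R^q$, and
$$\liminf\int_{\Omega_i}|\nabla u|^2\ge\int_D|\nabla\varphi|^2+\sum r_k\zeta_k^2 .\tag{8}$$

Conversely, suppose that $\psi\in H^1(D)$ vanishes near the $x_k$. The norms and energies of $\psi+\sum\zeta'_k\theta_k/\sigma_k$ converge to those of $(\psi,\zeta')$. Such pairs are dense in the form domain of $A$, since points have zero capacity. The min–max principle now gives (a).

Testing the eigenvalue equation with these functions, and using (7), shows that a limit $(\varphi,\zeta)$ of eigenfunctions is an eigenvector of $A$ with the limiting eigenvalue. Hence the energies converge, with equality in (8). It follows that $u\to\varphi$ strongly in $H^1(D)$ and that the energy in $P_{2w}\cup W$ tends to zero. This proves (b).

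**(c).** Test the equation with the function equal to $u-u^+$ on $C$, to $\theta u^\perp$ on $S$, and to $0$ elsewhere. This gives
$$\int_C|\nabla u|^2+\int_S\theta|\nabla u^\perp|^2+\frac1\ell\int_Su^\perp\partial_\eta u^\perp=O\big(\sigma L\|\nabla u\|_{L^2(C)}+w\big).$$
The third term is $O(w/\ell)=O(\sigma^2)$, so $\|\nabla u\|_{L^2(C)}\lesssim\sigma L$. By (5), (6) and $|S|\lesssim\sigma^4$, we obtain $\int u\theta=\sigma^2u^++O(\sigma^3L^2)$. Testing with $\theta$ and using (7) gives the second relation in (3).

For the first relation, fix a small $R>0$ and put $g_0=\log(R/2w)$. Define a test function $g$ as follows. At distance $a<R$ from $x$ in $P_R$, let $g=\log(R/\max(a,2w))$. Let $g=g_0$ on $W$, $g=g_0(1-\theta)$ on $S$, and $g=0$ elsewhere. If $m(a)$ is the mean of $u$ over the semicircle of radius $a$, then
$$\pi\big(m(2w)-m(R)\big)-g_0r\sigma^2(u^+-u^-)=\lambda\int ug=O(R)+o(1).$$
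The second term is $O(\sigma L)$. Moreover $m(2w)-u^-\to0$, because the energy in $P_{2w}\cup W$ tends to zero. Finally, $m(R)$ tends to the corresponding mean of $\varphi$, which is smooth up to the boundary. Letting $R\to0$ gives $u^-\to\varphi(x_k)$.

**(d).** Changing $r$ stretches the neck. So we may take $X_r=-(\ell/r)f(\eta)\,\partial_\eta$ on the resonator and $X_r=0$ on the rest of the domain. Here $f$ increases from $0$ to $1$ within the middle third of $S$, with $f'\lesssim1/\ell$. By (2),
$$h(u,v)[X_r]=\frac\ell r\int_Sf'(\eta)\,(u_\eta v_\eta-u_\xi v_\xi+\lambda uv).$$

Separate variables in $S$. The coefficient of the $n$-th transverse cosine solves $y''=(n^2\pi^2/w^2-\lambda)y$. Hence the $H^1$ norms of $u^\perp$ and $v^\perp$ on the middle third are exponentially small in $\ell/w\asymp\sigma^{-2}$. Their cross terms with $\bar u,\bar v$ integrate to zero.

Also $\bar u''=-\lambda\bar u$. With $U=1+|u^+|$, this gives $\bar u=O(U)$ and $\bar u'=(u^+-u^-)/\ell+O(\ell U)$, and likewise for $v$. Since $w/(r\ell)=\sigma^2$ and $\ell w\lesssim\sigma^4$, we get (4). ∎

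We also allow *idle* resonators, of size $\sigma=0$. An idle resonator adds nothing to the domain, but by convention adds its pitch to the list of eigenvalues. Its box is a point.

**Lemma 3.** *Let $\Omega_{t,c}$ be smooth domains, continuous in $t$ and smooth in $c$, that coincide with $\{\eta<0\}$ in $B_\delta$. Assume that the velocity fields of $c$ vanish on $B_\delta$. Attach finitely many resonators, possibly idle, with disjoint boxes in $B_\delta$.*

*(a) The eigenvalues are continuous in all the parameters. The sum of any separated group of eigenvalues has jointly continuous partial derivatives in $c$, in the pitches, and in each size where that size is positive.*

*(b) In Lemma 2(d), suppose $u\to\varphi$ and $v\to\psi$ on $D$, and the limiting eigenvalue $\lambda$ differs from $r_k$. Then, at the $k$-th resonator,*
$$\sigma^{-2}h(u,v)[X_r]\longrightarrow\frac{\lambda^2}{(r_k-\lambda)^2}\,\varphi(x_k)\psi(x_k).\tag{9}$$

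*(c) In Lemma 2, suppose $q=1$ and $r_1$ is a simple eigenvalue of $D$ whose eigenfunction does not vanish at $x_1$. Then the two eigenvalues of $\Omega_i$ that tend to $r_1$ are distinct for all large $i$.*

*Proof.* (a) Take a convergent sequence of parameters. Pass to a subsequence along which each size is identically zero, or is positive and tends to zero, or has a positive limit. Resonators of the first kind are direct summands. Include those of the third kind in $D_i$, and apply Lemma 2.

Derivatives along motions of $D_i$ converge, by (2) and the strong $H^1$ convergence. For a shrinking resonator, (4) gives $h(u,u)[X_r]\to\zeta_k^2$, which is the corresponding derivative for $A$. Now sum over an orthonormal basis of eigenfunctions for the group.

(b) By (3), $u^+$ is bounded and $u^+-u^-\to\lambda\varphi(x_k)/(r_k-\lambda)$. The same holds for $v$. Apply (4).

(c) A double eigenvalue has a normalized eigenfunction with $u^+=0$. A limit of such eigenfunctions has $\zeta_1=0$, so $\varphi$ is a normalized eigenfunction of $D$ with eigenvalue $r_1$. But (3) gives $\varphi(x_1)=0$, a contradiction. ∎

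## 4. Controlling finitely many eigenvalues

Let $\mathcal X=C_c^\infty(B_\varepsilon\setminus\{0\};\mathbb R^2)$. Let $\mathcal G$ be the group of homeomorphisms described in item 2 of the Theorem. Give it the topology of convergence of maps and their inverses, uniformly and in $C^\infty_{\rm loc}(\mathbb R^2\setminus\{0\})$. It is a topological group and admits a complete metric.

We use three terms.

* A continuous family is *flat* if, for some $\delta>0$, every $\Omega_t$ coincides with $\{\eta<0\}$ in $B_\delta$.
* A smooth domain is *$n$-regular* if $\mu_0<\mu_1<\dots<\mu_{n+1}$ and the functionals $h(u_i,u_i)$, $1\le i\le n$, are linearly independent on $\mathcal X$. Here $u_i$ is a normalized eigenfunction for $\mu_i$.
* A flat family is *$n$-frozen* if every $\Omega_t$ is $n$-regular and $\mu_i(\Omega_t)=\nu_i$ is independent of $t$ for $i\le n$.

Every flat family is $0$-frozen. We modify flat families by two operations.

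* **(O1)** Apply $\mathrm{id}+\sum_ic_i(t)X_i$, with fixed $X_i\in\mathcal X$ and small continuous $c(t)$. We write $\Omega_{t,c}=(\mathrm{id}+\sum c_iX_i)(\Omega_t)$.
* **(O2)** Attach finitely many resonators of positive size, depending continuously on $t$, with disjoint boxes in $B_\delta\cap\{\xi>0\}$. Here $\delta<\varepsilon$ is a radius of flatness.

Both operations preserve flatness. Both replace $\Omega_t$ by $\Psi_t(\Omega_t)$, for a continuous family of diffeomorphisms $\Psi_t$ supported in a compact subset of $B_\varepsilon\setminus\{0\}$. For (O2) this follows from isotopy extension in $B_\delta\cap\{\xi>0\}$.

A finite succession of these operations is *small* if the resulting $\Psi_t$ are uniformly close to the identity in $\mathcal G$ and the boundary lengths increase uniformly little. Thus (O1) is small when $c$ is small. Operation (O2) is small when $\delta$ and $\sum\sigma_k(1+1/r_k)$ are small, because any element of $\mathcal G$ supported in a small disc about $0$ is close to the identity.

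**Lemma 4 (independence).** *Let $(\Omega_t)$ be $n$-frozen and $N>n$. An arbitrarily small modification makes it an $n$-frozen family with the same $\nu_1,\dots,\nu_n$ and the following property.*

**(A)** *For every $t$, every $j$ with $n<j\le N$, and all nonzero eigenfunctions $\varphi,\psi$ for $\mu_j(\Omega_t)$, the functionals $h(u_1,u_1),\dots,h(u_n,u_n),h(\varphi,\psi)$ are independent on $\mathcal X$.*

*If $\mu_0<\dots<\mu_{N+1}$ for all $t$, we can instead make every domain $N$-regular. In both cases the change in $\mu_1,\dots,\mu_{N+1}$ can be made uniformly as small as we wish.*

*Proof.* A *test list* at $t$ is a list of triples $(\lambda_i,\varphi_i,\psi_i)$, where $\varphi_i,\psi_i$ are normalized eigenfunctions of $\Omega_t$ for $\lambda_i$, of the following form. In the first case it consists of $(\mu_i,u_i,u_i)$ for $1\le i\le n$ and one triple $(\mu_j,\varphi,\psi)$ with $n<j\le N$. In the second case it consists of $(\mu_i,u_i,u_i)$ for $1\le i\le N$.

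In both cases the $\lambda_i$ are positive and distinct. We must make the functionals $h(\varphi_i,\psi_i)$ independent for every test list.

By compactness, choose finitely many $X_i\in\mathcal X$ such that $c\mapsto(\mu_1,\dots,\mu_n)(\Omega_{t,c})$ has surjective derivative at $c=0$ for all $t$. Take a radius of flatness $\delta$ so small that these fields vanish on $B_\delta$. Fix a compact segment $I\subset(0,\delta)$ of the flat boundary and a number $r_*>\max_t\mu_{N+1}(\Omega_t)$.

An eigenfunction is analytic on $I$, by even reflection. It cannot vanish identically there, because its Cauchy data would then vanish. Hence $\varphi_i\psi_i\not\equiv0$ on $I$. It follows that the functions
$$g_i(x,r)=\frac{\lambda_i^2}{(r-\lambda_i)^2}\,\varphi_i(x)\psi_i(x),\qquad x\in I,\ r>r_*,$$
are linearly independent, since their poles in $r$ are distinct.

By elliptic regularity, the set of all test lists, for all $t$, is compact. So there are finitely many pairs $(x_k,r_k)$ such that the matrix $(g_i(x_k,r_k))_{i,k}$ has independent rows for every test list. After a slight perturbation, the $x_k$ are distinct.

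Attach the resonators $(x_k,r_k,\sigma)$, with a common small size $\sigma$. By Lemmas 3(a) and 1, there is a continuous $c(t,\sigma)$ that restores the eigenvalues $\nu_1,\dots,\nu_n$ and tends to zero uniformly as $\sigma\to0$. Since $r_k>r_*$, the eigenvalues up to index $N+1$ converge uniformly to those of $\Omega_t$.

Suppose independence failed for some test lists along a sequence $\sigma\to0$. By Lemma 2, a subsequence converges to a test list of the original family. By (9), the matrices $\big(\sigma^{-2}h(\varphi_i,\psi_i)[X_{r_k}]\big)_{i,k}$ converge to a matrix with independent rows. The fields $X_{r_k}$ extend to elements of $\mathcal X$, so this is a contradiction. ∎

**Lemma 5 (removing crossings).** *An $n$-frozen family with property (A) has an arbitrarily small modification of type (O1) that is $n$-frozen, has the same $\nu_1,\dots,\nu_n$, and satisfies $\mu_0<\dots<\mu_{N+1}$ for all $t$.*

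*Proof.* By compactness, choose finitely many fields and $c_0>0$ with the following property. For all $t$ and $|c|<c_0$, the domain $\Omega_{t,c}$ is $n$-regular, and (A) holds with the functionals restricted to the velocity fields of $c$.

Let $\mathcal S$ be the set of continuous functions $c(t)$ with $\sup|c|<c_0$ and $\mu_i(\Omega_{t,c(t)})=\nu_i$ for $i\le n$. It contains $0$. It is a closed subset of an open subset of a Banach space, so it is a Baire space.

We want the graph of $c$ to avoid the locally closed sets
$$\Sigma_{j,m}=\{(t,c):\mu_{j-1}<\mu_j=\dots=\mu_{j+m-1}<\mu_{j+m}\},\qquad n<j\le N,\ m\ge2.$$
Near a point of $\Sigma_{j,m}$, take the matrix $E$ of §2 and put $e=(E_{12},E_{11}-E_{22})$. Then $e=0$ on $\Sigma_{j,m}$.

At that point, the derivative of a nontrivial linear combination of the components of $e$ has the form $h(\varphi,\psi)$ with $\varphi,\psi\ne0$. This is because a nonzero traceless binary quadratic form is a product of two real linear forms. By (A), the map $(\mu_1,\dots,\mu_n,e)$ therefore has surjective $c$-derivative on a neighbourhood $U$ of the point.

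The sets $\Sigma_{j,m}$ are thus covered by countably many compact sets $Q$, each contained in such a $U$, with $e=0$ on $Q$. The functions in $\mathcal S$ whose graphs avoid a given $Q$ form an open set. We show that this set is dense.

Given $c\in\mathcal S$, let $T_0=\{t:(t,c(t))\in Q\}$. Choose a neighbourhood $T_1$ of $T_0$ in $T$ that is a finite union of compact intervals and over which the graph lies in $U$. Choose a cutoff $\chi$ supported in the relative interior of $T_1$ and equal to $1$ near $T_0$.

Approximate the plane curve $e(t,c(t))$, $t\in T_1$, by a piecewise linear curve $\tilde e(t)$ that misses $0$. By Lemma 1, a small change of $c$ keeps $\mu_1,\dots,\mu_n$ fixed and changes $e$ by $\chi\,(\tilde e-e)$. The change vanishes where $\chi=0$. Where $\chi=1$, the new graph avoids $Q$ because $e\neq0$. Elsewhere it avoids $Q$ because the old graph had positive distance from $Q$ there.

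By Baire's theorem, there are functions in $\mathcal S$ arbitrarily near $0$ whose graphs avoid every $Q$. ∎

## 5. Freezing more eigenvalues

**Proposition 6.** *Let $(\Omega_t)$ be $n$-frozen and $\Lambda>0$. An arbitrarily small modification makes it $M$-frozen for some $M>n$, with the same $\nu_1,\dots,\nu_n$ and with $\nu_M\ge\Lambda$.*

*Proof.* We may assume $\Lambda>\nu_n+1$. Choose $N>n$ with $\min_t\mu_{N+1}(\Omega_t)>\Lambda+2$. Apply Lemma 4, then Lemma 5, then the second case of Lemma 4. We may therefore also assume that every $\Omega_t$ is $N$-regular. Put
$$a_j(t)=\mu_j(\Omega_t),\qquad a=(a_1,\dots,a_N),\qquad\gamma=\min_{t\in T,\ 0\le j\le N}\big(a_{j+1}(t)-a_j(t)\big)>0 .$$
We use the maximum norm on $\mathbb R^N$.

Choose fields $X_{t,1},\dots,X_{t,N}$ in a fixed finite-dimensional subspace of $\mathcal X$, continuous in $t$, with $h(u_i,u_i)[X_{t,k}]=\delta_{ik}$. Use them to define $\Omega_{t,c}$ for $c\in\mathbb R^N$. Choose an arbitrarily small radius of flatness $\delta$ such that these fields vanish on $B_\delta$. Fix a compact segment $I\subset(0,\delta)$ of the flat boundary.

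**Step 1. One resonator near one eigenvalue.** Let $n<j\le N$. Attach to $\Omega_{t,c}$ a single resonator $(x,r,\sigma)$ with $x\in I$, $|r-a_j(t)|\le\gamma/4$ and $\sigma\ge0$. Let $m_1\le m_2\le\cdots$ be the positive eigenvalues, and put
$$\Phi=(m_1,\dots,m_{j-1},\ m_j+m_{j+1}-r,\ m_{j+2},\dots,m_{N+1})\in\mathbb R^N .$$
For $\sigma=0$ and small $c$, we have $\Phi=(\mu_1,\dots,\mu_N)(\Omega_{t,c})$.

By Lemma 3(a), we can choose $c_0>0$ and then $\sigma_1>0$, both arbitrarily small, so that the following hold for $|c|\le c_0$, $\sigma\le\sigma_1$ and all $t,j,x,r$ as above:

* the box lies in $B_\delta\cap\{\xi>0\}$;
* $m_{N+2}>\Lambda+1$, and the only possible coincidence among $m_1,\dots,m_{N+2}$ is $m_j=m_{j+1}$;
* $\|D_c\Phi-\mathrm{Id}\|\le\frac12$, and $|\Phi-a(t)|\le c_0/4$ at $c=0$.

By the contraction principle, the equation $\Phi=\beta$ has a unique solution with $|c|<c_0$ whenever $|\beta-a(t)|\le c_0/5$. This solution is continuous in all the parameters, and smooth in $(\beta,r,\sigma)$ for $\sigma>0$. For $\sigma=0$ it depends only on $t$ and $\beta$, and we call it $c(t,\beta)$.

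Put $\rho=\min(c_0,\gamma)/10$. For $|b-a(t)|\le\rho$ and $|\alpha|\le\rho$, set
$$r=b_j+\alpha,\qquad\text{and choose $c$ so that}\quad\Phi=b-\alpha\mathbf e_j ,$$
where $\mathbf e_j$ is the $j$-th unit vector. Then $m_j+m_{j+1}=2b_j$, and the remaining eigenvalues among $m_1,\dots,m_{N+1}$ are the $b_i$ with $i\ne j$. Consider the gap
$$G(\alpha,\sigma)=m_{j+1}-m_j .$$
It is continuous in $(\alpha,\sigma,t,b)$, and smooth in $(\alpha,\sigma,b)$ where $\sigma>0$ and $G>0$. At $\sigma=0$, the $j$-th eigenvalue of the domain is $b_j-\alpha$ and the pitch is $b_j+\alpha$. Hence
$$G(\alpha,0)=2|\alpha| .\tag{10}$$

**Step 2. A uniform gap.** *There is $s_0\in(0,\rho]$ with the following property. For every $t$ and $j$ one can choose $x\in I$ and $\sigma_0\in(0,\sigma_1)$ so that, whenever $|b-a(t)|\le s_0$, we have $G>s_0$ on the three sides $\alpha=\pm\rho$ and $\sigma=\sigma_0$ of the rectangle $\mathcal R=[-\rho,\rho]\times[0,\sigma_0]$.*

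First fix $t$ and $j$, and take $b=a(t)$. Choose $x\in I$ where the $j$-th eigenfunction of $\Omega_t$ is nonzero. Suppose that $G(\alpha_i,\sigma_i')=0$ along a sequence with $\sigma_i'>0$ and $\sigma_i'\to0$. Then $\alpha_i\to0$ by (10), so $c\to0$ and $r\to a_j(t)$. This contradicts Lemma 3(c).

So $G$ is positive on the three sides when $\sigma_0$ is small. By continuity, it has a positive lower bound there for all $(t',b)$ near $(t,a(t))$. Compactness of $T$ gives $s_0$.

**Step 3. The exchange.** Fix $t,j,b,x,\sigma_0$ as in Step 2. Let $s\in(0,s_0)$ be a regular value of $G$ on the interior of $\mathcal R$. The compact set $\{G=s\}$ is a smooth curve in the interior of $\mathcal R$. It meets $\partial\mathcal R$ exactly at the two points $(\pm s/2,0)$.

Near each of these two points, the set is described by prescribing the values of the simple eigenvalues $m_1,\dots,m_{N+1}$. At $\sigma=0$ these are $r$ and $\mu_1(\Omega_{t,c}),\dots,\mu_N(\Omega_{t,c})$, in some order. Their Jacobian in $(c,r)$ is therefore invertible, and it is continuous up to $\sigma=0$ by Lemma 3(a). By the implicit function theorem with the continuous parameter $\sigma$, the set is locally a continuous graph over $\sigma\ge0$.

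Thus $\{G=s\}$ is a compact topological one-manifold with exactly two boundary points. It contains an arc joining them, which we call an *exchange*. Along the arc, $m_1,\dots,m_{N+1}$ are constant: they are $b_j\pm s/2$ and the $b_i$ with $i\ne j$.

The resonator is idle at both ends. At one end, the domain has eigenvalue $b_j-s/2$ and the pitch is $b_j+s/2$. At the other end these two values are interchanged.

At interior points of the arc, the derivative of $(m_1,\dots,m_{N+1})$ in $(c,r,\sigma)$ is onto. Indeed, $c$ controls $m_j+m_{j+1}$ and the other $N-1$ eigenvalues. A suitable variation of $(\alpha,\sigma)$ fixes these $N$ quantities and changes $G$. At the ends, the derivative in $(c,r)$ is onto.

**Step 4. The grid.** Let $s_*=\min(s_0,\gamma,1)/8$. Choose a grid
$$\nu_n=y_0<y_1<\dots<y_P$$
with steps smaller than $s_*$ and with $y_P>\max(\Lambda+1,\max_ta_N(t))$.

Call $b\in\mathbb R^N$ *admissible at $t$* if $b_i=\nu_i$ for $i\le n$ and, for each $j>n$, the entry $b_j$ is a grid point with $|b_j-a_j(t)|<2s_*$. The entries of an admissible vector are positive and strictly increasing.

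Subdivide $T$ into finitely many closed intervals $J$, each with a vector $b^J$ that is admissible throughout $J$. At a common endpoint $t$ of two intervals, join their vectors by finitely many *moves* through vectors admissible at $t$. Each move takes one entry $b_j$ to an adjacent grid point.

For each move, fix $x$ and $\sigma_0$ from Step 2. Let $b$ be the midpoint of its two vectors, and let $s$ be the length of the grid step. We want $s$ to be a regular value of the corresponding $G$.

Apply Sard's theorem to the map $(b_{n+1},\dots,b_N,\alpha,\sigma)\mapsto(b_{n+1},\dots,b_N,G)$ on the set where $\sigma>0$ and $G>0$. It shows that $s$ is a regular value for almost every $(b_{n+1},\dots,b_N,s)$. With the grid indices held fixed, this vector is a surjective linear function of $(y_1,\dots,y_P)$. There are finitely many moves, and all our inequalities are strict. So, after a slight perturbation of $y_1,\dots,y_P$, Step 3 applies to every move.

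Choose $K$ with $\Lambda\le y_K<y_{K+1}<\Lambda+1$, and put
$$M=n+K,\qquad\boldsymbol\nu=(\nu_1,\dots,\nu_n,y_1,\dots,y_K).$$

**Step 5. A path with constant eigenvalues.** Let $Z$ be the locally compact space of data $(t,c,(x_k,r_k,\sigma_k)_{k\le K})$. Here $|c|<c_0$, and the $K$ resonators, possibly idle, have $x_1<\dots<x_K$ and disjoint boxes in $B_\delta\cap\{\xi>0\}$. Let $F:Z\to\mathbb R^M$ list the first $M$ positive eigenvalues.

A *resting state* with admissible vector $b$ is a point of $Z$ at which:

* all resonators are idle and $c=c(t,b)$;
* each of $y_1,\dots,y_K$ that is not an entry of $b$ is the pitch of exactly one resonator;
* all remaining resonators have pitch $y_{K+1}$.

In a resting state $F=\boldsymbol\nu$, and the next eigenvalue is at least $y_{K+1}$.

Over each component of $T$ we construct a path in $Z$, starting in a resting state. While $t$ crosses an interval $J$, we keep the resonators fixed and take $c=c(t,b^J)$. At a subdivision point we hold $t$ fixed and carry out the moves one at a time. Suppose a move takes $b_j$ from one of $y_k,y_{k+1}$ to the other.

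*If $k>K$,* move $b_j$ linearly and take $c=c(t,b)$. The first $M$ positive eigenvalues are unaffected.

*If $k\le K$,* some resonator has the destination as its pitch. For a destination at most $y_K$, this holds because the destination is not an entry of the current vector. For the destination $y_{K+1}$, it holds because $b_j=y_K$, so at most $K-1$ resonators have pitch at most $y_K$.

Slide the idle resonators along $(0,\delta)$, preserving their order, until this one is at the chosen point $x$ and the others lie outside $[x-\sigma_0,x+\sigma_0]$. Then perform the exchange of Step 3. We arrive at a resting state for the new vector.

Let $\Gamma\subset Z$ be the union of the resulting paths. On $\Gamma$ we have $F=\boldsymbol\nu$, and the next eigenvalue is at least $y_{K+1}$.

At every point of $\Gamma$, the derivative of $F$ with respect to $c$, the pitches and the positive sizes is onto. Indeed, the eigenvalue of each idle resonator is controlled by its own pitch, which affects nothing else. The other eigenvalues are controlled by Step 1, or by Step 3 during an exchange.

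**Step 6. Making all sizes positive.** For $\sigma'>0$ and small $p=(p^c,p^r,p^\sigma)$, define $z\oplus p$ by the substitutions
$$c\mapsto c+p^c,\qquad r_k\mapsto r_k+p^r_k,\qquad\sigma_k\mapsto\sigma_k+(\sigma_k-\sigma')_+\,p_k^\sigma .$$
By Lemma 3(a), $F(z\oplus p)$ and its $p$-derivative are continuous for $z$ near $\Gamma$ and small $p$. By Step 5 and compactness, we can fix $\sigma'$ so small that this derivative is onto at $p=0$ on all of $\Gamma$. It is then onto on a compact neighbourhood $Y$ of $\Gamma$.

Parametrize the path over a component $[t',t'']$ of $T$ by $\tau\in[t',t'']$. Its $t$-coordinate $t(\tau)$ is nondecreasing and onto. For small $\kappa>0$, replace $t(\tau)$ by $(1-\kappa)t(\tau)+\kappa\tau$, and replace every $\sigma_k$ by $\sigma_k+\kappa$.

The new path lies in $Y$ and is a continuous graph over $t$, with all sizes positive. On it, $F\to\boldsymbol\nu$ uniformly as $\kappa\to0$. Lemma 1 gives a continuous correction $p(t)$, tending to zero uniformly, after which $F=\boldsymbol\nu$ exactly. The sizes remain positive.

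We now have a flat family of actual smooth domains. For small $\kappa$, we still have $\mu_{M+1}>y_K$, and the derivative of $F$ is still onto. All the variations used have velocity fields in $\mathcal X$. So the family is $M$-frozen, with $\nu_M=y_K\ge\Lambda$.

Finally, the modification is small. The numbers $\delta,c_0,\sigma_1$ were arbitrarily small. At each point of $\Gamma$ at most one resonator has positive size; that size is at most $\sigma_1$, and its pitch is at least $\gamma/2$. The extra boundary length introduced in Step 6 tends to zero with $\kappa$. ∎

## 6. Proof of the Theorem

**Flattening.** After rotations about $0$ depending continuously on $t$, which we undo at the end, $\Omega_t$ is $\{\eta<f_t(\xi)\}$ near $0$, with $f_t(0)=f_t'(0)=0$. Let $\chi\in C_c^\infty(B_1)$ equal $1$ near $0$. For small $\delta$, the map
$$H_t^0(\xi,\eta)=\big(\xi,\ \eta-\chi(\xi/\delta,\eta/\delta)f_t(\xi)\big)$$
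is a diffeomorphism in $\mathcal G$ that is $C^1$-close to the identity. It makes the family flat, hence $0$-frozen, and adds less than $\varepsilon/2$ to the boundary length.

**Iteration.** Repeated use of Proposition 6 gives families $\Omega_t^m=H_t^m(\Omega_t)$ and one strictly increasing sequence $(\nu_j)$. The $m$-th family is $M_m$-frozen with these values, where $M_m\ge m$ and $\nu_{M_m}\ge m$. In particular $\nu_j\to\infty$.

Once stage $m\ge1$ is constructed, choose $\delta_m>0$ with the following property. For each $t$ and each $j\le m$, there is a $(j+1)$-dimensional space $V_{m,j,t}\subset H^1(\Omega_t^m)$ of functions that vanish in $B_{\delta_m}$ and have Rayleigh quotient at most $\nu_j+1/m$. To obtain these spaces, multiply the first $m+1$ eigenfunctions by a logarithmic cutoff at $0$. These eigenfunctions are bounded in $C^1$ uniformly in $t$, so $\delta_m$ can be chosen independently of $t$.

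We make each modification, from stage $k-1$ to stage $k$, so small that the following hold uniformly in $t$:

* the distance from $H_t^k$ to $H_t^{k-1}$, in a fixed complete metric on $\mathcal G$, is less than $2^{-k}$;
* the boundary length increases by less than $2^{-k-1}\varepsilon$;
* for each $m$ with $1\le m<k$,
$$\big\|D\big(H_t^k\circ(H_t^m)^{-1}\big)-\mathrm{Id}\big\|<1/m\quad\text{outside }B_{\delta_m}.\tag{11}$$

This is possible because there are only finitely many conditions at each stage, they are open, and the identity modification satisfies them.

The maps $H_t^m$ converge in $\mathcal G$, uniformly in $t$, to maps $H_t$. This proves items 2 and 3. Item 4 follows from lower semicontinuity of length under uniform convergence. It remains to compute the min–max values of $\Omega_t^\infty=H_t(\Omega_t)$.

**Upper bound.** Transport $V_{m,j,t}$ to $\Omega_t^\infty$ by $H_t\circ(H_t^m)^{-1}$. By (11), in the limit $k\to\infty$,
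$$\mu_j(\Omega_t^\infty)\le\big(1+O(1/m)\big)(\nu_j+1/m).$$
Letting $m\to\infty$ gives $\mu_j(\Omega_t^\infty)\le\nu_j$.

**Lower bound.** Functions vanishing near $0$ are dense in $H^1(\Omega_t^\infty)$. To see this, first truncate a function to make it bounded, and then multiply by a logarithmic cutoff. This needs no boundary regularity. So in the min–max principle it suffices to consider $(j+1)$-dimensional spaces $V$ of such functions.

The maps $H_t^m\circ H_t^{-1}$ tend to the identity in $C^1$ away from $0$. They transport $V$ to subspaces of $H^1(\Omega_t^m)$ whose largest Rayleigh quotients converge to that of $V$. For $m\ge j$, each of these quotients is at least $\mu_j(\Omega_t^m)=\nu_j$. Hence $\mu_j(\Omega_t^\infty)\ge\nu_j$.

Thus $\mu_j(\Omega_t^\infty)=\nu_j$ for all $j$ and $t$. Since $\nu_j\to\infty$, each of these Neumann Laplacians has compact resolvent, and its spectrum consists exactly of the simple eigenvalues $\nu_0,\nu_1,\nu_2,\dots$. ∎
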